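\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[left=2.1cm,top=2.25cm,right=2.1cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\Ha}{\mathcal H}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Harmonic measure and critical branched transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the behaviour at large exponents of the universal dimension spectrum of harmonic measure for arbitrary bounded domains in $\R^n$. The largest possible Hausdorff dimension of the set where harmonic measure has local dimension at most $\alpha$ is $n-(c_n+o(1))\alpha^{1-n}$. The constant $c_n$ is expressed in terms of a Faber--Krahn constant and the cost per scale of branched transport at the critical exponent. In the plane we show that $c_2>1$. Consequently, the universal integral means spectrum of bounded univalent functions is strictly smaller than Kraetzer's conjectured value $t^2/4$ when $t<2$ is close to $2$.
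\end{abstract}
\maketitle

\section{Introduction}

This paper connects the density theorem of Jones and Makarov \cite{JM} for harmonic measure with the theory of branched transport \cite{Gi,MSM,Xia}. The question is how large the set of boundary points can be at which harmonic measure decays no faster than a given power of the radius. Let $\omega$ be the harmonic measure of a bounded domain $\Omega\subset\R^n$, $n\ge2$, with respect to a fixed pole. The universal dimension spectrum is
\begin{equation}\label{e.spectrum}
F_n(\alpha)=\sup_\Omega\,\dim_{\mathrm H}\Bigl\{x\in\partial\Omega:\liminf_{r\to0}\frac{\log\omega(B(x,r))}{\log r}\le\alpha\Bigr\}\,.
\end{equation}
A closely related quantity is the universal integral means spectrum $\B(t)$. This is the infimum of the numbers $\gamma$ such that
\[
\int_0^{2\pi}|f'(re^{i\vartheta})|^t\,d\vartheta=O\bigl((1-r)^{-\gamma}\bigr)\,,\qquad r\to1\,,
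\]
for every bounded univalent function $f$ in the unit disc. Makarov \cite{Ma} showed that $\B$ is a Legendre type transform of the dimension spectrum of simply connected planar domains. Kraetzer \cite{Kr}, extending a conjecture of Carleson and Jones \cite{CJ}, conjectured that $\B(t)=t^2/4$ for $|t|\le2$. This corresponds to the dimension spectrum $2-1/\alpha$.

Jones and Makarov \cite{JM} confirmed the order of magnitude predicted by these formulas as $\alpha\to\infty$. For simply connected planar domains the codimension is of order $1/\alpha$, and
\begin{equation}\label{e.JM}
\B(t)=t-1+O\bigl((2-t)^2\bigr)\,,\qquad t\to2\,.
\end{equation}
Baranov and Hedenmalm \cite{BH} found another approach, which covers complex exponents with a logarithmic loss. Since $t^2/4=t-1+(2-t)^2/4$, Kraetzer's conjecture predicts the coefficient $1/4$ in \eqref{e.JM}.

Our main contribution is the exact asymptotic formula for $F_n$ in every dimension. It involves two constants. The first one is
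\[
\Lambda_n=|B^{n-1}|\,j_n^{\,n-1}\,,
\]
where $|B^{n-1}|$ is the volume and $j_n^2$ is the first Dirichlet eigenvalue of the unit ball in $\R^{n-1}$. In particular, $\Lambda_2=\pi$. For the second constant, distribute a unit mass from the center of the unit cube evenly to the centers of its $2^{mn}$ dyadic subcubes along a tree. Suppose that moving a mass $\theta$ over a distance $\ell$ costs $\theta^{1-1/n}\ell$, and let $T_m$ be the infimum of the total cost, see Definition~\ref{d.forest}. We set
\[
\kappa_n=\lim_{m\to\infty}\frac{T_m}{m\log2}\,.
\]
The limit exists, and $0<\kappa_n\le\sqrt n/(2\log2)$ by Lemma~\ref{l.kappa}.

\begin{theorem}\label{t.main}
Let $n\ge2$. Then
\[
\lim_{\alpha\to\infty}\alpha^{n-1}\bigl(n-F_n(\alpha)\bigr)=\Lambda_n\kappa_n^n\,.
\]
The same is true if the lower limit in \eqref{e.spectrum} is replaced by the upper limit.
\end{theorem}

No regularity, connectedness or capacity density of the boundary is assumed. To our knowledge, even the existence of the limit is new for $n=2$. In the plane, an inequality of Ahlfors and Beurling gives $\pi\kappa_2^2\ge1$, which is exactly the conjectured value. We show that equality does not hold.

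\begin{theorem}\label{t.plane}
We have $\pi\kappa_2^2>1$, and
\begin{equation}\label{e.means}
\limsup_{t\uparrow2}\frac{\B(t)-t+1}{(2-t)^2}\le\frac1{4\pi\kappa_2^2}<\frac14\,.
\end{equation}
In particular, $F_2(\alpha)<2-1/\alpha$ for all large $\alpha$, and $\B(t)<t^2/4$ for all $t<2$ close to $2$.
\end{theorem}

We do not know a closed formula for $\kappa_n$. The domains that we construct need not be simply connected, and therefore we do not claim equality in \eqref{e.means}. For comparisons between arbitrary and simply connected planar domains, we refer to \cite{BMS,U}.

The strategy of the proof is explained by a model computation. Suppose that $\Omega$ is a tree of thin tubes. Along a round tube of length $\ell$ and cross-sectional area $\sigma$, the logarithm of the Green function drops by about $(\Lambda_n/\sigma)^{1/(n-1)}\ell$. This drop affects all boundary points lying behind the tube, say a proportion $\theta$ of them. On the other hand, the tube removes the volume $\sigma\ell$ from the space available to the boundary. If the two losses are balanced by the choice of $\sigma$, their sum is a multiple of $\theta^{1-1/n}\ell$. The main work is to find such a tree in an arbitrary domain. There the removed volume is replaced by the entropy of a Frostman measure, and the walls of the tubes are replaced by cubes which support a boundary Poincar\'e inequality.

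The outline of the paper is as follows. Section~\ref{s.prelim} contains the notation and some classical tools. In Section~\ref{s.transport} we study the constant $\kappa_n$ and prove that $\pi\kappa_2^2>1$. The entropy estimates and the Poincar\'e inequality are given in Section~\ref{s.entropy}. The key estimate for subharmonic functions, Theorem~\ref{t.growth}, is proved in Section~\ref{s.growth}. Asymptotically extremal domains are constructed in Section~\ref{s.tubes}, and our main results are deduced in Section~\ref{s.spectra}.

We conclude with some remarks on related work. The alternative between small Hausdorff content and decay of harmonic measure goes back to Bourgain \cite{Bo}, who proved that harmonic measure has dimension less than $n$; see also Lewis and Wu \cite{LW}. Badger and Jain \cite{BJ} recently bounded this dimension by $n-1+e^{-2}$. Their result concerns $\omega$-typical points, whereas Theorem~\ref{t.main} is governed by points at which $\omega$ is exceptionally small. The power $n-1$ appears, with unspecified constants, in the estimates of Koskela and Rohde \cite{KR} for mean porous sets and H\"older domains. Our growth estimate combines the slicing method of Carleman \cite{Ca} and Friedland--Hayman \cite{FH} with exponential weights as in Agmon \cite{Ag}. Sums of entropies over scales are a standard tool in dimension theory, see \cite{HS}. Finally, the strict inequality in Theorem~\ref{t.plane} has a predecessor in the work of Hedenmalm \cite{He} and Ivrii \cite{Iv}, which disproved the analogue of Kraetzer's conjecture for quasidiscs of small distortion.

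\section{Preliminaries}\label{s.prelim}

We fix $n\ge2$ and write $\beta=1-1/n$, $j=j_n$, $\Lambda=\Lambda_n$ and $\kappa=\kappa_n$. The letter $C$ denotes positive constants, which depend only on $n$ unless otherwise indicated. The Lebesgue measure of a set $A$ is $|A|$. We let $Q_0=[0,1)^n$, and $\D_k$ is the family of half-open dyadic subcubes of $Q_0$ with side length $2^{-k}$. The center of a cube $Q$ is $c_Q$.

Subharmonic functions are upper semicontinuous, so they attain their maxima on compact sets. If $u\ge0$ is subharmonic, we write $M_Q=\max_{\ol Q}u$. Such a function belongs to $W^{1,2}_{\mathrm{loc}}$, and testing with $\psi^2u$ gives
\begin{equation}\label{e.cacc}
\|\nabla(\psi u)\|_2\le\|u\nabla\psi\|_2
\end{equation}
for all Lipschitz functions $\psi$ with compact support in the domain of $u$.

Let $\Omega$ be a bounded domain. Its Green function with pole $z_0$ extends to a subharmonic function $G\ge0$ in $\R^n\setminus\{z_0\}$, whose Riesz measure is a constant multiple of $\omega$. The function $G$ vanishes on $\partial\Omega$ outside a polar set, and polar sets have Hausdorff dimension at most $n-2$; see \cite{AG}. Testing with a smooth cutoff function gives
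\begin{equation}\label{e.green}
\omega(B(x,r))\le Cr^{n-2}\max_{\ol B(x,2r)}G\,,\qquad 0<2r<|x-z_0|\,.
\end{equation}

We need the Faber--Krahn inequality for small subsets of a sphere. For each $\eta>0$ there is $\sigma_0>0$ such that
\begin{equation}\label{e.FK}
\|g\|_{L^2(S)}\le(1+\eta)(\sigma/\Lambda)^{1/(n-1)}\|\nabla g\|_{L^2(S)}
\end{equation}
whenever $S\subset\R^n$ is a sphere of radius $t$, $g\in W^{1,2}(S)$, and $\Ha^{n-1}(\{g\ne0\})\le\sigma\le\sigma_0t^{n-1}$. Indeed, caps are extremal by spherical symmetrization \cite{Sp,FH}, and small caps are almost isometric to balls in $\R^{n-1}$. The following variant applies to functions which are only small outside a small set.

\begin{lemma}\label{l.FK}
Let $0<\eta<1$. There are constants $\sigma_1>0$ and $C_\eta\ge1$, depending on $n$ and $\eta$, with the following property. If $S$ is a sphere of radius $t$, $A\subset S$ is a Borel set with $\sigma=\Ha^{n-1}(A)\le\sigma_1t^{n-1}$, and $0\le g\in W^{1,2}(S)$, then
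\[
\|g\|_{L^2(S)}\le(1+\eta/2)(\sigma/\Lambda)^{1/(n-1)}\|\nabla g\|_{L^2(S)}+C_\eta\|g\|_{L^2(S\setminus A)}\,.
\]
\end{lemma}

\begin{proof}
We may assume that $\sigma>0$. Define $\lambda\ge0$ by $\lambda^2\eta\sigma=8\int_{S\setminus A}g^2$. By Chebyshev's inequality, the set $\{g>\lambda\}$ has measure at most $(1+\eta/8)\sigma$. We apply \eqref{e.FK}, with $\eta/8$ in place of $\eta$, to $(g-\lambda)_+$. The claim follows, since $\int_S\min\{g,\lambda\}^2\le(1+8/\eta)\int_{S\setminus A}g^2$.
\end{proof}

\section{Critical branched transport}\label{s.transport}

In this section we define the transport cost and prove the lower bounds that are needed later. The cost was introduced by Gilbert \cite{Gi}. It is well known that $\beta=1-1/n$ is the critical exponent for the irrigation of Lebesgue measure, see \cite{BCM}.

\begin{definition}\label{d.forest}
Let $m\ge1$. An \emph{$m$-forest} is a finite rooted forest whose vertices are placed in $\ol{Q_0}$, together with a marked vertex in $\ol Q$ for each $Q\in\D_m$. Each edge $e$ is drawn as a segment of length $|e|$, and crossings of the segments are ignored. The \emph{basin} $D_e$ is the union of the cubes $Q\in\D_m$ whose marked vertex is joined to its root through $e$, and $\theta_e=|D_e|$ is the \emph{flux} of $e$. The \emph{cost} of the forest is $\sum_e\theta_e^\beta|e|$.

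An \emph{$m$-tree} is an $m$-forest with a single root, placed at $c_{Q_0}$, in which the marked vertex of each $Q$ is placed at $c_Q$. The infimum of the costs of all $m$-trees is denoted by $T_m$.
\end{definition}

We may delete edges of zero flux and contract edges of zero length without changing the cost. Any two basins are either disjoint or nested.

Consider an $m$-tree. If $y$ is an interior point of an edge $e$, we write $D_y=D_e$ and $\theta(y)=\theta_e$, and we let $\xi(y)$ be the unit tangent of $e$ pointing away from the root. For $x\in Q\in\D_m$, let $\gamma_x$ be the path from the root to the marked vertex of $Q$. The kernel
\[
K(x,y)=\frac{\xi(y)\cdot(x-y)}{|x-y|^2}
\]
is the derivative of $-\log|x-y|$ along $\gamma_x$ with respect to arc length $s$. Fubini's theorem and scaling give
\begin{equation}\label{e.calibration}
\int\!\!\int_{D_y}K(x,y)\,dx\,ds(y)=\sum_{Q\in\D_m}\int_Q\log\frac{|x-c_{Q_0}|}{|x-c_Q|}\,dx=m\log2\,.
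\end{equation}

\begin{lemma}\label{l.kappa}
The limit defining $\kappa$ exists, and $0<\kappa\le\sqrt n/(2\log2)$. Moreover, $T_m\ge\kappa m\log2$ for all $m$.
\end{lemma}

\begin{proof}
Attach a rescaled $m'$-tree to each marked vertex of an $m$-tree. The cost of each of the $2^{mn}$ copies is multiplied by $2^{-m}2^{-mn\beta}=2^{-mn}$. Hence $T_{m+m'}\le T_m+T_{m'}$, and the limit exists and equals $\inf_mT_m/(m\log2)$. A star shows that $T_1\le\sqrt n/2$. Since $\int_D|x-y|^{-1}\,dx\le C|D|^\beta$ for all measurable sets $D$, identity \eqref{e.calibration} gives $\kappa>0$.
\end{proof}

Allowing many roots near the boundary saves only a bounded amount.

\begin{lemma}\label{l.forest}
If all roots of an $m$-forest are within distance $2^{-m}$ of $\partial Q_0$, then its cost is at least $\kappa m\log2-C$.
\end{lemma}

\begin{proof}
We extend the forest to an $m$-tree at a bounded cost. By H\"older's inequality, any $J$ edges with total flux at most one satisfy $\sum\theta_e^\beta\le J^{1/n}$. Call a dyadic cube a boundary cube if its closure meets $\partial Q_0$. Join each marked vertex to the center of its cube. Join each of the at most $2^{mn}$ roots in use to the center of a boundary cube in $\D_m$ whose closure contains it. These edges cost at most $2\sqrt n$. Then, for $k=m,\dots,1$, join the center of each boundary cube in $\D_k$ to the center of its parent. There are at most $C2^{k(n-1)}$ such cubes, so generation $k$ costs at most $C2^{-k/n}$. The claim follows from Lemma~\ref{l.kappa}.
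\end{proof}

In the plane, the sharp bound for the inner integral in \eqref{e.calibration} is the inequality of Ahlfors and Beurling \cite{AB}, in which discs are extremal. The point of the next proof is that the basins cannot all be close to discs.

\begin{theorem}\label{t.strict}
We have $\kappa_2>1/\sqrt\pi$.
\end{theorem}

\begin{proof}
Let $n=2$ and consider an $m$-tree. Define $R(y)$ by $\pi R(y)^2=\theta(y)$. The set
\[
B_y=\{x:K(x,y)>1/(2R(y))\}
\]
is a disc of radius $R(y)$ with $y\in\partial B_y$. By the mean value property, $\int_{B_y}K\,dx=\sqrt{\pi\theta(y)}$. Since $|B_y|=|D_y|$, we have
\begin{equation}\label{e.defect}
\Delta(y):=\sqrt{\pi\theta(y)}-\int_{D_y}K\,dx=\int_{D_y\triangle B_y}\Bigl|K-\frac1{2R(y)}\Bigr|\,dx\ge0\,.
\end{equation}
By \eqref{e.calibration}, the cost equals $\pi^{-1/2}(m\log2+\int\Delta\,ds)$, and so $\kappa_2\ge1/\sqrt\pi$. Assume that equality holds. Then there are $m$-trees with $\int\Delta\,ds\le\delta_m^3m$, where $0<\delta_m\to0$. Below, $o(1)$ refers to $m\to\infty$.

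Call $y$ \emph{round} if $\Delta(y)\le\delta_m\theta(y)^{1/2}$. For $0<\lambda<1/4$, the set where $|K-1/(2R)|\le\lambda/R$ has area at most $C\lambda R^2$. Hence \eqref{e.defect} gives
\begin{equation}\label{e.round}
|D_y\triangle B_y|\le C\delta_m^{1/2}\theta(y)\qquad\text{if $y$ is round.}
\end{equation}
Call a pair $(x,y)$ with $x\in D_y$ \emph{bad} if $y$ is not round or $K(x,y)\le1/(4R(y))$. The points which are not round contribute at most $\delta_m^2m$ to the cost. Using \eqref{e.defect} for the other bad pairs, we obtain
\begin{equation}\label{e.bad}
\iint_{\text{bad}}\bigl(\theta(y)^{-1/2}+K_+(x,y)\bigr)\,dx\,ds(y)\le C\delta_m^2m\,.
\end{equation}

We first find a round point with few bad pairs at its own scale. For each integer $i$, consider the round points with $2^{-i-1}<R(y)\le2^{-i}$. Let $Y_i$ contain one such point for each of their maximal basins. We claim that, for large $m$,
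\begin{equation}\label{e.many}
\sum_i\sum_{y\in Y_i}\theta(y)\ge m/C\,.
\end{equation}
Along $\gamma_x$, the function $\log|x-y|$ descends through an interval whose length has mean at least $m\log2$ over $x\in Q_0$. Almost every value in this interval is taken at a point where $K>0$. The values taken in this way on a subset of $\gamma_x$ have measure at most the integral of $K_+$ over the subset. By \eqref{e.bad}, the bad pairs therefore account for a mean length $o(m)$. The pairs with $|x-y|\le R(y)/2$ account for at most
\[
\int\!\!\int_{B(y,R(y)/2)}K_+\,dx\,ds=\int R\,ds=(1/\pi+o(1))\,m\log2\,.
\]
For the remaining pairs, $y$ is round and $R(y)/2<|x-y|<4R(y)$. Each index $i$ thus accounts for a length at most $\log16$, and only if $x\in D_y$ for some $y\in Y_i$. This proves \eqref{e.many}.

For $y_0\in Y_i$, let $I(y_0)$ be the integral of $\theta(y)^{-1/2}$ over the bad pairs with $x\in D_{y_0}$ and $\delta_m\le2^i|x-y|\le1/\delta_m$. Each pair is counted at most $C\log(1/\delta_m)$ times. By \eqref{e.bad} and \eqref{e.many}, we can choose a round point $y_0$ with $I(y_0)=o(1)\theta(y_0)$. We translate and rescale so that $y_0=0$ and $R(y_0)=1$. Then $R\le1$ beyond $y_0$. The rescaled squares of $\D_m$ have side length $o(1)$, since a union of them approximates a unit disc by \eqref{e.round}.

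Fix a small constant $\varrho>0$, and choose $x$ uniformly from $D_{y_0}$. Let $\Gamma_x$ be the part of $\gamma_x$ from $y_0$ to its first subsequent point in $\ol B(x,\varrho)$. With probability $1-o(1)$, the point $x$ is \emph{typical} in the following sense: $|x|\le2$, and the points $y\in\gamma_x$ beyond $y_0$ for which $(x,y)$ is bad and $\varrho/2\le|x-y|\le3$ have total length $o(1)$. If $(x,y)$ is not bad, then $\log|x-y|$ decreases at $y$ with speed at least $1/4$. Hence, for typical $x$, the arc $\Gamma_x$ stays in $B(x,2+o(1))$ and has length at most $4\log(2/\varrho)+o(1)$. Its $\varrho$-neighbourhood has area at most $C\varrho\log(2/\varrho)$.

Choosing two points independently, we conclude that if $\varrho$ is small, there are typical points $x$ and $x'$ such that $\Gamma_x$ avoids $\ol B(x',\varrho)$ and $\Gamma_{x'}$ avoids $\ol B(x,\varrho)$. Neither arc is an initial part of the other. Thus they separate at a vertex $y$ with $|x-y|>\varrho$ and $|x'-y|>\varrho$. Within distance $o(1)$ beyond $y$ there are points $y_1\in\gamma_x$ and $y_2\in\gamma_{x'}$ such that $(x,y_1)$ and $(x',y_2)$ are not bad. Within distance $o(1)$ before $y$ there is a round point $y_3$, possibly $y_0$ itself. The basins $D_{y_1}$ and $D_{y_2}$ are disjoint subsets of $D_{y_3}$, and all three radii $R(y_i)$ lie in $[\varrho/8,1]$.

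Passing to a subsequence and using \eqref{e.round}, we obtain two disjoint discs inside a third one, all three having a common boundary point. This is impossible, because the first two are then internally tangent to the third at the same point.
\end{proof}

\section{Entropy and thick cubes}\label{s.entropy}

Here we show that a measure of nearly full dimension gives rise to a boundary Poincar\'e inequality in most cubes. Let $\nu$ be a Borel probability measure on $Q_0$, and let $f_k$ be the function which equals $\nu(Q)/|Q|$ on each $Q\in\D_k$. We write $\Phi(t)=t\log t-t+1$ and
\[
E_k=\int_{Q_0}f_k\,\Phi(f_{k+1}/f_k)\,dx\,,
\]
where the integrand is zero if $f_k=0$. For integers $0\le a<b$ we have
\begin{equation}\label{e.chain}
\sum_{k=a}^{b-1}E_k=\int f_b\log f_b\,dx-\int f_a\log f_a\,dx=\int f_a\,\Phi(f_b/f_a)\,dx\,.
\end{equation}
We use the following elementary inequalities, valid for $t\ge0$ and $0<\eta<1$:
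\begin{equation}\label{e.Phi}
\Phi(t)\ge(\sqrt t-1)^2\,,\qquad \Phi(t)\ge1-\eta-t\log(1/\eta)\,.
\end{equation}

\begin{definition}
A point $x$ is \emph{$k$-concentrated} if $f_i(x)>2^{(i-k)/2}f_k(x)$ for some $i>k$. The $\nu$-measure of the set of these points is denoted by $\tau_k$. A cube $P\in\D_k$ is \emph{thick} if $\nu(P)>0$ and the $k$-concentrated points in $P$ have measure at most $\nu(P)/2$.
\end{definition}

The cubes of $\D_k$ which are not thick have total $\nu$-measure at most $2\tau_k$. The next lemma is a version of the familiar fact that a lower bound for Hausdorff content implies a boundary Poincar\'e inequality; compare with \cite[Section~5]{HK}.

\begin{lemma}\label{l.poincare}
Let $u\ge0$ be upper semicontinuous, with $u=0$ at $\nu$-almost every point. Let $P\in\D_k$ be thick, and assume that $g\in W^{1,2}(P)$ and that $|g|$ is bounded by a multiple of $u$. Then
\[
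\int_Pg^2\,dx\le C4^{-k}\int_P|\nabla g|^2\,dx\,.
\]
\end{lemma}

\begin{proof}
Let $\nu'$ be the normalized restriction of $\nu$ to the points of $P$ which are not $k$-concentrated. Then $\nu'(Q)\le2\cdot2^{(i-k)/2}|Q|/|P|$ for $Q\in\D_i$ and $i\ge k$. Let $g_i(x)$ be the mean of $g$ over the cube of $\D_i$ containing $x$. If $u(x)=0$, then $g_i(x)\to0$. Hence the mean $g_P$ of $g$ over $P$ satisfies
\[
|g_P|\le\sum_{i\ge k}\int|g_{i+1}-g_i|\,d\nu'\le\frac C{|P|}\sum_{i\ge k}2^{-i}2^{(i-k)/2}\int_P|\nabla g|\,dx\le\frac{C2^{-k}}{|P|}\int_P|\nabla g|\,dx\,.
\]
The usual Poincar\'e inequality for $g-g_P$ completes the proof.
\end{proof}

\begin{lemma}\label{l.count}
Let $0<\eps\le1/8$, $A\ge1$, and let $L\ge1$ be an integer. Assume that $f_k\le A2^{\eps\max\{k,L\}}$ for all $k$. Then
\[
\sum_{k\le2L}\tau_k\le C\eps L+CA\,.
\]
\end{lemma}

\begin{proof}
Let $\ell_l=\log(f_{l+1}/f_l)$ where $f_{l+1}>2^{1/4}f_l$, and let $\ell_l=0$ elsewhere. Since $t\log t\le C\Phi(t)$ for $t\ge2^{1/4}$, we have $\int\ell_l\,d\nu\le CE_l$.

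If $x$ is $k$-concentrated with an index $i\le4L$, then $i-k\le C\sum_{k\le l<i}\ell_l(x)$. Starting from the smallest such $k$, we can cover all such $k$ by disjoint intervals $[k,i)$ of this kind. Their number is therefore at most $C\sum_{l<4L}\ell_l(x)$. By \eqref{e.chain}, the $\nu$-integral of this bound is at most $C\eps L+C\log A$.

If $k\le2L$ and $x$ is $k$-concentrated with an index $i>4L$, then $f_k(x)<A2^{\eps i-i/4}\le A2^{-L/2}$. For each $k$, the set of these points has $\nu$-measure at most $A2^{-L/2}$. The claim follows by summing over $k$.
\end{proof}

\section{Growth of subharmonic functions}\label{s.growth}

The following lemma is the central estimate of the paper. It bounds the transport cost of $m$ scales by the decay of a subharmonic function and the entropy of a measure on its zero set. The parameter $N$ corresponds to the ratio of length to width in the tubes of the model computation. It is essential that $q$, $C_0$ and $C_1$ are independent of $m$.

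\begin{lemma}\label{l.block}
Let $0<\eta<1/10$. There are an integer $q=q(n,\eta)\ge1$ and constants $C_0=C_0(n)$ and $C_1=C_1(n,\eta)\ge1$ such that the following holds for all $m\ge1$ and $N\ge N_0(n,\eta,m)$. Let $u\ge0$ be subharmonic near $\ol{Q_0}$ with $M_{Q_0}>0$, and let $\nu$ be a probability measure on $Q_0\cap\{u=0\}$. Write $a=\lfloor\log_2N\rfloor$, $b=a+m+q$, and
\[
\mathcal G=\sum_{Q\in\D_m}\nu(Q)\log\frac{M_{Q_0}}{M_Q}\,,\qquad
\mathcal E=\sum_{k=a}^{b-1}E_k\,,\qquad
\mathcal R=\tau_b+\sum_{k<a}2^{(k-a)/2}E_k\,,
\]
where terms with $\nu(Q)=0$ are omitted. Then
\begin{equation}\label{e.block}
(1-7\eta)\kappa m\log2\le\frac\beta N\,\mathcal G+\frac{N^{n-1}}{n\Lambda}\,\mathcal E+C_1N^{n-1}\mathcal R+C_0\,.
\end{equation}
\end{lemma}

\begin{proof}
In this proof $o(1)$ refers to $N\to\infty$ with $\eta$ and $m$ fixed, uniformly in $u$ and $\nu$. We may assume that $\mathcal G<\infty$ and $\mathcal E+\mathcal R\le CmN^{1-n}$, since otherwise \eqref{e.block} is clear. Then $\sum_{k<b}E_k\le CmN^{3/2-n}=o(1)$. By \eqref{e.chain} and \eqref{e.Phi}, it follows that $\|f_b-1\|_1=o(1)$. In particular, for large $N$,
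\begin{equation}\label{e.uniform}
\nu(Q)\ge(1-\eta)|Q|\quad\text{and}\quad M_Q>0\qquad\text{for all }Q\in\D_m\,.
\end{equation}

\emph{Step 1: the holes.} Let $H$ be the union of the cubes in $\D_b$ which are not thick. Then $\nu(H)\le2\tau_b$, and hence $|H|=o(1)$. By Lemma~\ref{l.poincare},
\begin{equation}\label{e.walls}
\|g\|_{L^2(Q_0\setminus H)}\le C2^{-b}\|\nabla g\|_{L^2(Q_0)}
\end{equation}
whenever $g\in W^{1,2}(Q_0)$ and $|g|$ is bounded by a multiple of $u$.

For $k<a$, call a cube $P\in\D_{k+1}$ \emph{rough} if $|f_{k+1}^{1/2}-f_k^{1/2}|>(\eta/12)2^{(k-a)/8}$ on $P$. By \eqref{e.Phi}, the number $J_k$ of these cubes satisfies
\[
J_k2^{-k}\le C\eta^{-2}2^{k(n-1)}2^{(a-k)/4}E_k\le C\eta^{-2}N^{n-1}2^{3(k-a)/4}E_k\,.
\]
If $J_k\ge1$, this implies $2^{-5k/4}\le C\eta^{-2}m2^{-a/4}$. Thus all rough cubes have diameter $o(1)$, and
\begin{equation}\label{e.rough}
\sum_{P\text{ rough}}\diam(P)\le C\eta^{-2}N^{n-1}\mathcal R\,.
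\end{equation}
Let $H'$ be the part of $H$ outside the rough cubes. Since $f_0=1$ and $\sum_{k<a}2^{(k-a)/8}<12$, we have $f_a\ge(1-\eta)^2$ on $H'$. Therefore \eqref{e.chain} and \eqref{e.Phi} give
\begin{equation}\label{e.holes}
\mathcal E\ge\int_{H'}f_a\Phi(f_b/f_a)\,dx\ge(1-\eta)^3|H'|-2\tau_b\log(1/\eta)\,.
\end{equation}

Let $h=2^{-mn}$ and $r=\eta h$. Suppose that $\ol B(z,r)\subset Q_0$, and let $\psi$ be a standard cutoff function for this ball. We apply the submean value inequality, and then \eqref{e.walls} and \eqref{e.cacc} with $g=\psi u$. For large $N$, this gives
\begin{equation}\label{e.double}
u(z)^2\le Cr^{-n}\int(\psi u)^2\,dx\le Cr^{-n}\bigl(|H|+4^{-b}r^{n-2}\bigr)\max_{\ol B(z,r)}u^2\le\frac14\max_{\ol B(z,r)}u^2\,.
\end{equation}

\emph{Step 2: one edge.} Let $x\in Q_0$ satisfy $u(x)>0$ and $\dist(x,\partial Q_0)>h$. Let $x^+$ be a maximum point of $u$ in $\ol B(x,h)$, and define
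\[
V(x)=\{z\in B(x,(1-\eta)h):u(z)>u(x)/2\}\,.
\]
By \eqref{e.double},
\begin{equation}\label{e.levels}
u(x)/2<u\le u(x^+)/2\qquad\text{in }V(x)\,.
\end{equation}
In particular, $u(x^+)\ge2u(x)$. Let $\lambda(x)$ be the sum of the diameters of the rough cubes which meet $B(x,h)$. We claim that, for $2^{-mn}\le\theta\le1$,
\begin{equation}\label{e.edge}
(1-4\eta)\theta^\beta h\le\frac{\beta\theta}N\log\frac{u(x^+)}{u(x)}+\frac{N^{n-1}}{n\Lambda}|V(x)\cap H'|+\lambda(x)\,.
\end{equation}

Let $I$ be the set of $t\in(\eta h,(1-\eta)h)$ for which the sphere $S_t=\partial B(x,t)$ meets no rough cube, and write $\sigma(t)=\Ha^{n-1}(S_t\cap V(x)\cap H)$. Then
\begin{equation}\label{e.I}
|I|\ge(1-2\eta)h-\lambda(x)\,,\qquad\int_I\sigma(t)\,dt\le|V(x)\cap H'|\,.
\end{equation}
If $t\in I$ and $\sigma(t)\le n\Lambda N^{1-n}$, we set
\[
\rho(t)=\min\bigl\{2^{m+1}N,\ (1-\eta)(\Lambda/\sigma(t))^{1/(n-1)}\bigr\}\,,
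\]
and otherwise we set $\rho(t)=0$. For every $t\in I$,
\begin{equation}\label{e.amgm}
(1-\eta)\theta^\beta\le\frac{\beta\theta}N\rho(t)+\frac{N^{n-1}}{n\Lambda}\sigma(t)\,.
\end{equation}
Indeed, if $\sigma(t)>n\Lambda N^{1-n}$, the last term exceeds one. If $\rho(t)=2^{m+1}N$, the first term on the right is at least $2^m\theta\ge\theta^\beta$. In the remaining case we use the arithmetic--geometric mean inequality with weights $\beta$ and $1/n$.

It remains to estimate $\int\rho\,dt$. We regard $\rho$ also as the radial function $\rho(|z-x|)$, and define
\[
v=(u-u(x)/2)_+\,,\qquad\psi(z)=\exp\Bigl(\int_{|z-x|}^\infty\rho(t)\,dt\Bigr)-1\,,\qquad g=\psi v\,.
\]
The function $g$ vanishes outside $V(x)$. For large $N$, Lemma~\ref{l.FK} applies on almost every sphere $S_t$ with $\rho(t)>0$, with $A=S_t\cap V(x)\cap H$. We multiply by $\rho(t)$, take $L^2$-norms in $t$, and use \eqref{e.walls}. This yields the Hardy type inequality
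\[
\|\rho g\|_2\le\bigl(1-\eta/2+CC_\eta2^{m+1}N2^{-b}\bigr)\|\nabla g\|_2\le(1-\eta/4)\|\nabla g\|_2\,.
\]
Here $2^{m+1}N2^{-b}\le2^{2-q}$, and we fix $q=q(n,\eta)$ so that the last inequality holds. Since $v$ is subharmonic and $|\nabla\psi|=\rho(\psi+1)$, inequality \eqref{e.cacc} gives $\|\nabla g\|_2\le\|\rho g\|_2+\|\rho v\|_2$. Consequently,
\[
\|g\|_2\le Ch\|\nabla g\|_2\le Ch\eta^{-1}\|\rho v\|_2\le C(n,\eta,m)Nu(x^+)\,.
\]
On $B(x,\eta h)$ we have $\psi=\exp(\int\rho\,dt)-1$, and the mean of $v$ over this ball is at least $u(x)/2$. It follows that, for large $N$,
\[
\int\rho\,dt\le\log\frac{u(x^+)}{u(x)}+\log\bigl(C(n,\eta,m)N\bigr)\le\log\frac{u(x^+)}{u(x)}+\eta hN\,.
\]
Integrating \eqref{e.amgm} over $I$ and using \eqref{e.I}, we obtain \eqref{e.edge}.

\emph{Step 3: the forest.} We treat the cubes $Q\in\D_m$ one after another. For each $Q$ we create a marked vertex at a maximum point of $u$ in $\ol Q$. Starting there, we repeat the following rule at the current vertex $x$.
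\begin{itemize}
\item[(i)] If $\dist(x,\partial Q_0)\le h$, we declare $x$ to be a root and stop.
\item[(ii)] Otherwise, if $V(x)$ meets $V(y)$ for a previously created regular edge $[y,y^+]$, we join $x$ to the vertex $y^+$ by a \emph{link} and stop.
\item[(iii)] Otherwise, we create a new vertex at $x^+$ and a \emph{regular edge} $[x,x^+]$, and continue from $x^+$.
\end{itemize}
The process terminates, since $u$ is bounded and at least doubles along regular edges. By \eqref{e.levels}, the sets $V(\cdot)$ along one chain are disjoint. Thus a link always leads to an earlier chain, and we obtain an $m$-forest. In case (ii), inequality \eqref{e.levels} also gives $u(x)<u(y^+)$. Hence $u$ increases along every edge towards the root. If $\theta_x$ is the flux of the regular edge $[x,x^+]$, then telescoping and \eqref{e.uniform} give
\begin{equation}\label{e.drop}
\sum_x\theta_x\log\frac{u(x^+)}{u(x)}\le\sum_{Q\in\D_m}|Q|\log\frac{M_{Q_0}}{M_Q}\le\frac{\mathcal G}{1-\eta}\,.
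\end{equation}

There are at most $2^{mn}$ links, each of length at most $3h$, so their total cost is at most $3$. By Lemma~\ref{l.forest}, we have $\sum_x\theta_x^\beta h\ge\kappa m\log2-C$.

The sets $V(x)$ of the regular edges are pairwise disjoint by construction. Their centers are $(1-\eta)h$-separated, because $|x-y|<(1-\eta)h$ and $u(x)\le u(y)$ imply $y\in V(x)\cap V(y)$. For large $N$, each rough cube has diameter at most $h$, and so it meets at most $C$ of the balls $B(x,h)$. Summing \eqref{e.edge} over the regular edges and using \eqref{e.rough} and \eqref{e.drop}, we find that
\[
(1-4\eta)(\kappa m\log2-C)\le\frac{\beta\,\mathcal G}{(1-\eta)N}+\frac{N^{n-1}}{n\Lambda}|H'|+C\eta^{-2}N^{n-1}\mathcal R\,.
\]
We multiply by $(1-\eta)^3$ and apply \eqref{e.holes} to obtain \eqref{e.block}.
\end{proof}

Averaging Lemma~\ref{l.block} over locations and scales gives the main result of this section.

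\begin{theorem}\label{t.growth}
Let $0<c<\Lambda\kappa^n$. For every $\alpha\ge\alpha_0(n,c)$ there is $r_0=r_0(n,c,\alpha)>0$ with the following property. Let $u$ be subharmonic in $(-1,2)^n$ with $0\le u\le1$, let $0<r<r_0$, and write $\eps=c\alpha^{1-n}$. Then the set
\[
Z=\Bigl\{x\in[1/4,3/4]^n:u(x)=0\text{ and }\max_{\ol B(x,r)}u\ge r^\alpha\Bigr\}
\]
carries no probability measure $\nu$ satisfying
\begin{equation}\label{e.frostman}
\nu(B(x,\varrho))\le\varrho^n\min\{\varrho,r\}^{-\eps}\qquad\text{for all }x\in\R^n\text{ and }\varrho>0\,.
\end{equation}
In particular, $|Z|\le Cr^\eps$.
\end{theorem}

\begin{proof}
The parameters $\eta$ and $m$ are chosen at the end, depending on $n$ and $c$ only. Let $\alpha$ be so large that $\eps\le1/8$ and $N=\alpha/\kappa\ge N_0(n,\eta,m)$. Suppose that counterexamples $(u,\nu)$ exist for arbitrarily small $r$.

Choose $L$ with $2^{-L-3}<r\le2^{-L-2}$. By averaging, we can translate $u$ and $\nu$ by a vector in $[0,2^{-L})^n$ so that a set of measure at least $2^{-n}$ lies in the concentric halves of the cubes of $\D_L$. We replace $\nu$ by its normalized restriction to this set. Then $f_k\le C2^{\eps\max\{k,L\}}$ for all $k$, and $M_Q\ge r^\alpha$ whenever $Q\in\D_L$ and $\nu(Q)>0$. Thus the numbers $W_k=\sum_{Q\in\D_k}\nu(Q)\log(1/M_Q)$ satisfy
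\[
0\le W_k\le\alpha(L+3)\log2\,,\qquad0\le k\le L\,.
\]
If $L\ge b$, then \eqref{e.chain} and Lemma~\ref{l.count} give
\[
\sum_{k<L+b}E_k\le\eps(L+b)\log2+C\,,\qquad\sum_{k\le L+b}\tau_k\le C\eps L+C\,.
\]

Let $0\le k\le L-m$. For each $Q\in\D_k$ with $\nu(Q)>0$, we rescale $Q$ to $Q_0$ and apply Lemma~\ref{l.block} to $u$ and the normalized restriction of $\nu$ to $Q$. Multiplying by $\nu(Q)$ and summing over $Q$, we obtain
\begin{align*}
(1-7\eta)\kappa m\log2&\le\frac\beta N(W_{k+m}-W_k)+\frac{N^{n-1}}{n\Lambda}\sum_{i=a}^{b-1}E_{k+i}\\
&\qquad+C_1N^{n-1}\Bigl(\tau_{k+b}+\sum_{0\le i<a}2^{(i-a)/2}E_{k+i}\Bigr)+C_0\,.
\end{align*}
Now we sum over $k$, divide by $mL\log2$, and let $L\to\infty$ along the counterexamples. Since $b-a=m+q$ and $N^{n-1}\eps=c\kappa^{1-n}\le\Lambda\kappa$, the result is
\[
(1-7\eta)\kappa\le\frac{\beta\alpha}N+\frac{N^{n-1}\eps}{n\Lambda}+\frac{C(n,\eta)}m=\kappa\Bigl(1-\frac1n+\frac c{n\Lambda\kappa^n}\Bigr)+\frac{C(n,\eta)}m\,.
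\]
Since $c<\Lambda\kappa^n$, this is false if first $\eta$ is chosen small and then $m$ large. The last assertion follows by considering normalized Lebesgue measure on $Z$.
\end{proof}

\section{Domains made of tubes}\label{s.tubes}

In this section we show that the constant in Theorem~\ref{t.growth} is optimal. We thicken an almost optimal tree and repeat it in a self-similar way.

\begin{theorem}\label{t.example}
Let $c>\Lambda\kappa^n$. For every sufficiently large $\alpha$ there is a bounded domain $\Omega\subset\R^n$ such that
\[
\dim_{\mathrm H}\Bigl\{x\in\partial\Omega:\limsup_{r\to0}\frac{\log\omega(B(x,r))}{\log r}\le\alpha\Bigr\}\ge n-c\alpha^{1-n}\,.
\]
\end{theorem}

\begin{proof}
Fix $0<\eta<1$ with $(1+\eta)^{3n+1}\Lambda\kappa^n<c$. Choose $m$ and an $m$-tree with cost $T\le(1+\eta)\kappa m\log2$. By projecting the vertices to the convex hull of the marked vertices, we may assume that the tree lies in the interior of $Q_0$. We may also assume that all edges have positive length and flux. Let
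\[
N=\frac\alpha{(1+\eta)^2\kappa}\,,\qquad w_e=\frac{j\,\theta_e^{1/n}}N\,,
\]
and let $U$ be the union of the open $(1+\eta)w_e$-neighbourhoods of the edges $e$. We assume throughout that $N$ is large, so that $U$ lies in the interior of $Q_0$.

For $Q\in\D_m$, let $S_Q$ be the homothety taking $Q_0$ onto $Q$. For a word $\mathbf i=Q_1\dots Q_k$ in the alphabet $\D_m$, write $S_{\mathbf i}=S_{Q_1}\circ\dots\circ S_{Q_k}$. We define $\Omega=\bigcup_{\mathbf i}S_{\mathbf i}(U)$, where the empty word is included. This is a bounded domain, since $U$ is connected and $c_Q\in U\cap S_Q(U)$. We take $c_{Q_0}$ as the pole.

We first construct a large set outside $\Omega$. Let $d$ be the least integer with $2^{-md}\le N^{-2}$. Call a word $\mathbf i$ of length $d$ \emph{forbidden} if $S_{\mathbf i}(\ol{Q_0})$ meets $U$. The proportion $\delta$ of forbidden words satisfies
\[
\delta\le(1+\eta)^n|B^{n-1}|\sum_ew_e^{n-1}|e|=(1+\eta)^n\Lambda N^{1-n}T\,,
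\]
and so $d\delta\to0$ as $N\to\infty$. We use a standard counting argument, compare with \cite{Mi}. Let $p_k$ be the proportion of words of length $k$ without forbidden subwords. Then $p_k=1$ for $k<d$, and $p_{k+1}\ge p_k-\delta p_{k+1-d}$ for $k+1\ge d$. Since $(1-(1+\eta)\delta)^{-d}\le1+\eta$, induction gives $p_{k+1}\ge(1-(1+\eta)\delta)p_k$ for all $k$. Hence the infinite words without forbidden subwords form a subshift of finite type with topological entropy $Dm\log2$, where
\begin{equation}\label{e.dim}
n-D\le(1+\eta)^{n+3}\Lambda\kappa N^{1-n}\le c\alpha^{1-n}\,.
\end{equation}

Let $\mathbb P$ be the Parry measure \cite{Pa} of an irreducible component with maximal entropy. It is invariant and ergodic, it has entropy $Dm\log2$, and each cylinder of length $k$ has measure either zero or comparable to $2^{-mkD}$. Let $\nu$ be its image under the natural coding map into $\ol{Q_0}$, and let $\Sigma$ be the support of $\nu$. Then $\nu(B(x,r))$ is comparable to $r^D$ for $x\in\Sigma$ and $0<r\le1$, with constants that may depend on $N$. Moreover, $\Sigma\cap\Omega=\emptyset$, because every code of a point in $S_{\mathbf i}(U)$ begins with $\mathbf i$ followed by a forbidden word. The first letter has entropy at least $Dm\log2$ under $\mathbb P$, so its distribution tends to the uniform one as $N\to\infty$.

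Next we estimate the probability that Brownian motion passes through one tube. Let $r_1=\frac12\min_ew_e$, and consider an edge $e$ from $y$ to $y'$. Choose coordinates $(t,z)\in\R\times\R^{n-1}$ in which $y=0$ and $y'=(|e|,0)$. The cylinder $(-\eta w_e,|e|)\times\{|z|<w_e\}$ lies in $U$. Let $\varphi$ be the first Dirichlet eigenfunction of $B^{n-1}$, with $\varphi(0)=\max\varphi=1$. The harmonic function
\[
\varphi(z/w_e)\,\frac{\sinh(j(t/w_e+\eta))}{\sinh(j(|e|/w_e+\eta))}
\]
is a lower bound for the probability of leaving the cylinder through the end $t=|e|$. This end is contained in $\ol B(y',w_e)$, while $B(y',(1+\eta)w_e)\subset U$, and the ratio $r_1/w_e$ is independent of $N$. Using also Harnack's inequality near $y$, we see that Brownian motion started in $\ol B(y,r_1)$ hits $\ol B(y',2^{-m}r_1)$ before leaving $U$ with probability at least $c_1\exp(-j|e|/w_e)$. Here $c_1>0$ is independent of $N$.

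Let $B_0=\ol B(c_{Q_0},r_1)$. By the strong Markov property, Brownian motion started in $B_0$ hits $S_Q(B_0)$ before leaving $U$ with probability at least $\exp(-\zeta(Q))$, where
\[
\zeta(Q)=N\sum_{e:\,Q\subset D_e}\theta_e^{-1/n}|e|+C_2
\]
and $C_2$ is independent of $N$. The uniform average of $\zeta$ over $\D_m$ is $NT+C_2$. Therefore the $\mathbb P$-expectation of $\zeta(Q_1)$ is at most $(1+\eta)NT\le\alpha m\log2$.

Let $x\in\Sigma$ have the code $Q_1Q_2\dots$, and write $r=\sqrt n\,2^{-mk}$ with $k$ large. Brownian motion started at the pole reaches $S_{Q_1\dots Q_k}(B_0)\subset\ol B(x,r)$ inside $\Omega$ with probability at least $\exp(-\sum_{i\le k}\zeta(Q_i))$. From there it hits $\Sigma$ before leaving $B(x,2r)$ with probability at least $c_2>0$, where $c_2$ is independent of $x$ and $k$. This is Bourgain's estimate \cite{Bo}: since $D>n-2$, the Green potential of $\nu|_{\ol B(x,r)}$ in $B(x,2r)$ is bounded above by a multiple of $r^{D+2-n}$, it is bounded below by such a multiple on $\ol B(x,r)$, and the maximum principle applies. Thus
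\[
\omega(B(x,2\sqrt n\,2^{-mk}))\ge c_2\exp\Bigl(-\sum_{i\le k}\zeta(Q_i)\Bigr)\,.
\]
By the ergodic theorem, $\nu$-almost every point belongs to the set in the statement. This set therefore has dimension at least $D$, and \eqref{e.dim} completes the proof.
\end{proof}

\section{Universal spectra}\label{s.spectra}

We now combine Theorems~\ref{t.strict}, \ref{t.growth} and \ref{t.example} to prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $0<c<\Lambda\kappa^n$, let $\alpha$ be large, and write $\eps=c(\alpha+1)^{1-n}<1$. By Theorem~\ref{t.example}, both assertions follow once we show that $F_n(\alpha)\le n-\eps$.

Suppose that the set in \eqref{e.spectrum} has dimension larger than $n-\eps$ for some domain $\Omega$. By Frostman's lemma, it carries a nonzero finite measure $\nu_0$ with $\nu_0(B(x,\varrho))\le\varrho^{n-\eps'}$, where $0<\eps'<\eps$. This measure does not charge polar sets, so $G=0$ at $\nu_0$-almost every point. After a restriction and a rescaling, we may assume that $\nu_0$ is carried by $[1/4,3/4]^n$ and that a positive multiple $u$ of $G$ is subharmonic and at most one in $(-1,2)^n$.

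By \eqref{e.green}, $\nu_0$-almost every point belongs to infinitely many of the sets
\[
Z_L=\Bigl\{x\in[1/4,3/4]^n:u(x)=0\text{ and }\max_{\ol B(x,2^{-L})}u\ge2^{-(\alpha+1)L}\Bigr\}\,.
\]
By the Borel--Cantelli lemma, $\nu_0(Z_L)\ge L^{-2}$ for infinitely many $L$. If such an $L$ is large, then the normalized restriction of $\nu_0$ to $Z_L$ satisfies \eqref{e.frostman} with $r=2^{-L}$. This contradicts Theorem~\ref{t.growth}, applied with $\alpha+1$.
\end{proof}

Inequality \eqref{e.means} could be deduced from Theorem~\ref{t.main} and the results in \cite{Ma}. For completeness, we derive it directly from the volume estimate in Theorem~\ref{t.growth}.

\begin{proof}[Proof of Theorem~\ref{t.plane}]
By Theorems~\ref{t.main} and \ref{t.strict}, it suffices to prove the first inequality in \eqref{e.means}. Fix $0<c<c'<\pi\kappa_2^2$. Choose $\alpha_1\ge\alpha_0(2,c')$ such that $c'/(\alpha+2)\ge c/\alpha$ for all $\alpha\ge\alpha_1$. We show that $\B(t)\le t-1+(2-t)^2/(4c)$ whenever $0<2-t<\min\{1,c/\alpha_1\}$.

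Let $f$ be bounded and univalent, with image $\Omega$. Constants may now depend on $f$, $t$, $c$ and $c'$. Let $G$ be the Green function given by $G(f(z))=\log(1/|z|)$, extended by zero. For small $\delta>0$, choose equally spaced points $z_i$ on the circle $|z|=1-\delta$ with consecutive distances between $\delta$ and $2\delta$, and put $d_i=\delta|f'(z_i)|$. By Koebe's theorems,
\begin{equation}\label{e.koebe}
\int_0^{2\pi}|f'((1-\delta)e^{i\vartheta})|^t\,d\vartheta\le C\delta^{1-t}\sum_id_i^t\,,
\end{equation}
and the discs $B_i=B(f(z_i),d_i/8)$ are disjoint subsets of $\Omega$. We have $G\le2\delta$ on $B_i$, while $G\ge4\delta$ at some point within distance $Cd_i$ of $B_i$. Moreover, $d_i\ge\delta^2/C$, and the discs $B_i$ tend uniformly to $\partial\Omega$ as $\delta\to0$.

For a dyadic number $\rho<1$, let $J(\rho)$ be the number of indices with $\rho\le d_i<2\rho$. Only $O(\log(1/\delta))$ of these numbers are nonzero. By \eqref{e.koebe}, it remains to prove that
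\begin{equation}\label{e.last}
J(\rho)\rho^t\le C\delta^{-(2-t)^2/(4c)}\,.
\end{equation}
Define $\alpha$ by $\delta=\rho^\alpha$. If $\alpha\ge4c/(2-t)$, then \eqref{e.last} follows from the area bound $J(\rho)\rho^2\le C$.

Otherwise, let $\bar\alpha=\max\{\alpha,\alpha_1\}$. Cover a neighbourhood of $\partial\Omega$ by finitely many squares whose closed sixfold dilates do not contain $f(0)$. In each of them we rescale and apply Theorem~\ref{t.growth} to a fixed multiple of $(G-2\delta)_+$, with the constant $c'$, the radius $C\rho$ and the exponent $\lceil\bar\alpha\rceil+1$. This is allowed for small $\delta$, since only finitely many exponents occur and $\rho\le\delta^{(2-t)/(4c)}$. The resulting sets $Z$ cover the discs counted by $J(\rho)$, and hence $J(\rho)\rho^2\le C\rho^{c/\bar\alpha}$. If $\alpha\le\alpha_1$, this gives $J(\rho)\rho^t\le C$. If $\alpha>\alpha_1$, it gives
\[
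J(\rho)\rho^t\le C\delta^{c/\alpha^2-(2-t)/\alpha}\le C\delta^{-(2-t)^2/(4c)}\,.
\]
This proves \eqref{e.last}, and the proof is complete.
\end{proof}

\end{document}
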